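\documentclass{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\numberwithin{equation}{section}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\bP}{{\bf P}}
\newcommand{\bA}{{\bf A}}
\newcommand{\be}{{\bf e}}
\newcommand{\cH}{{}^p\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\prim}{{\rm prim}}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hdg}{Hdg}

\begin{document}

\title{On the Newton polygons of an arbitrary projective variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We extend Mazur's estimate for the Newton polygon of a smooth complete
intersection over a finite field to all closed subvarieties of
projective space and all cohomological degrees. The Newton polygon of
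Frobenius lies on or above the Hodge polygon of a smooth complete
intersection formed from the largest degrees of the defining
equations. This bound is optimal. We prove it for all local complete
intersections, and for arbitrary varieties unless the leading degrees
coincide. In that case we prove it with one degree raised by one.
\end{abstract}
\maketitle

\section{Introduction}

Let $X\subseteq\bP^n$ be the zero set of forms
$f_1,\dots,f_r\in{\bf F}_q[x_0,\dots,x_n]$ of degrees
$d_1\geq\dots\geq d_r\geq2$. (Linear equations can be removed by
passing to a subspace. A form is allowed to be zero.) Put $m=\dim X$
and assume $0\leq m<n$. Fix a prime $\ell$ different from the
characteristic $p$, let $H^i_\prim(X)$ be the cokernel of the map
$H^i(\bP^n)\to H^i(X)$ on $\ell$-adic cohomology, and put
$P_i(t)=\det(I-t\,{\rm Frob}\mid H^i_\prim(X))$. Then
\[ Z(X/{\bf F}_q,t)=\frac{\prod_{i=0}^{2m}P_i(t)^{(-1)^{i+1}}}
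{(1-t)(1-qt)\cdots(1-q^mt)}. \]
We form Newton polygons using any $p$-adic valuation of the algebraic
numbers in $\bar{\bf Q}_\ell$, normalized by ${\rm ord}_q\,q=1$.

When $X$ is a smooth complete intersection of codimension $r$, only
$P_m(t)$ can be nontrivial, and its Newton polygon lies on or above a
Hodge polygon that depends only on $n$ and the $d_a$. This is due to
Dwork \cite{DW} for hypersurfaces and to Mazur \cite{MA} in general.
Adolphson and Sperber \cite[Theorem 1.1]{AS} proved it by Dwork's
method. For arbitrary $X$, the \emph{first} slope of $P_i(t)$ has been
estimated in terms of the degrees by Esnault--Katz \cite{EK},
Esnault--Wan \cite{EW}, and Wan--Zhang \cite{WZ1,WZ2}, refining the
theorem of Ax and Katz \cite{KA1}. The \emph{length} of the polygon, a
Betti number, has been estimated by Maxim--P\u{a}unescu--Tib\u{a}r
\cite{MPT}, Wan--Zhang \cite{WZ3}, and Pan--Zhang--Zhang \cite{PZZ}.
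The closest work to ours is \cite{WZ3}, where singular complete
intersections are treated by degenerating perverse sheaves, and where
the same method gives a semicontinuity theorem for the Newton polygons
of exponential sums. The case $r=c$ of Theorem \ref{main} below is
within reach of that method. Our concern is the whole polygon when
there are any number of further equations.

To state the results, let $h_e(w;d_1,\dots,d_c)$ be the primitive
Hodge number $h^{e,w-e}$ of a smooth complex complete intersection of
dimension $w$ and multidegree $(d_1,\dots,d_c)$. For $i/2\leq k\leq i$
and $n-r\leq k<n$, put
\[ R_{i,k}(t)=\prod_{e=0}^{2k-i}
(1-q^{e+i-k}t)^{h_e(2k-i;\,d_1,\dots,d_{n-k})}. \]
We say that $P(t)$ \emph{lies above} $R(t)$ if $\deg P\leq\deg R$ and
the Newton polygon of $P$ lies on or above that of $R$ over the
interval $[0,\deg P]$. By the Lefschetz theorem, $P_i(t)=1$ for
$i<n-r$.

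\begin{theorem}\label{main}
Let $n-r\leq i\leq2m$, and put $k=\min(i,m)$ and $c=n-k$. Then
$P_i(t)$ lies above $R_{i,k}(t)$ under either of the following
conditions:\\
{\bf (a)} $r>c$ and $d_1>d_{c+1}$;\\
{\bf (b)} away from a finite set of points, $X$ is locally the zero
set of $c$ regular functions on $\bP^n$.\\
If neither condition holds, then $d_1=\dots=d_{c+1}$, and the
conclusion holds with $d_1$ replaced by $d_1+1$ in the definition of
$R_{i,k}(t)$.
\end{theorem}

Condition (a) places no restriction on the geometry of $X$. Condition
(b) holds if $r=c$. It also holds, whatever the equations, if $X$ has
pure dimension and is smooth, or is a local complete intersection, or
has only isolated singularities. The following two results need
neither condition.

\begin{theorem}\label{graded}
For $n-r\leq i\leq2m$, the perverse filtration of $H^i_\prim(X)$ gives
a factorization $P_i(t)=\prod_kP_{i,k}(t)$, where
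$\max(i/2,n-r)\leq k\leq\min(i,m)$, such that $P_{i,k}(t)$ lies above
$R_{i,k}(t)$ for each $k$.
\end{theorem}

\begin{theorem}\label{IH}
If $X$ has pure dimension $m$, then the polynomial
$\det(I-t\,{\rm Frob})$ on the intersection cohomology
$IH^m(X)/H^m(\bP^n)$ lies above $R_{m,m}(t)$.
\end{theorem}

{\it Remark}. None of the polygons $R_{i,k}$ can be raised or
shortened. By Illusie \cite{IL}, over a large enough finite field
there is an ordinary smooth complete intersection
$V\subseteq\bP^{n-i+k}$ of multidegree $(d_1,\dots,d_{n-k})$. Let
$X\subseteq\bP^n$ be defined by the same equations, the remaining
forms being zero. Then $\dim X=k$ and
$H^i_\prim(X)=H^{2k-i}_\prim(V)(k-i)$, so $P_i=P_{i,k}$ has the same
Newton polygon as $R_{i,k}$. We have not been able to decide whether
the increase of $d_1$ in the last sentence of Theorem \ref{main} is
ever necessary.

The proofs use the theorem for smooth complete intersections as an
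input. Section 2 sets up notation. The main step is in section 3:
when a general hypersurface degenerates, the part of lower weight of
the special fibre forces extra classes to exist on the general fibre.
In section 4 these classes pay for the passage from a complete
intersection containing $X$ to $X$ itself. Section 5 proves Theorems
\ref{graded} and \ref{IH} and case (b) of Theorem \ref{main}, and
section 6 finishes the proof of Theorem \ref{main}. The general
results we need on slopes in families and on torus actions are in the
appendix, section 7.

\section{Slopes and general sections}

Put $E=\bar{\bf Q}_\ell$. Varieties, complexes, and morphisms are
defined over finite extensions of ${\bf F}_q$, which we enlarge as
needed, renormalizing slopes accordingly. All complexes are mixed, and
cohomology is taken over $\bar{\bf F}_q$. A complex on a closed subset
of $\bP^n$ is regarded as a complex on $\bP^n$, and $H^a(F)$ means
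$H^a(\bP^n,F)$. The symbols $D^{\geq0}$, $D^{\leq0}$, $\tau_{\geq0}$,
$\cH^a$ refer to the perverse $t$-structure. We use from \cite{BBD}
Artin's vanishing theorem, the weight filtration $W_\bullet$ of a
perverse sheaf, and geometric semisimplicity and hard Lefschetz for
pure perverse sheaves.

If Frobenius acts on a vector space $V$ with slopes
$\sigma_1,\dots,\sigma_b$, define a function of $\lambda\in{\bf R}$ by
\[ \|V\|(\lambda)=\sum_{a=1}^b\max(\lambda-\sigma_a,0). \]
This is nonnegative and additive in exact sequences. It is the maximum
of $x\lambda-y$ over the points $(x,y)$ of the Newton polygon. Hence
$\|V\|\leq\|V'\|$ exactly when the polynomial of $V$ lies above that
of $V'$. Put $(L\varphi)(\lambda)=\varphi(\lambda-1)$, so that
$\|V(-1)\|=L\|V\|\leq\|V\|$. Put
\[ \Hdg(w;d_1,\dots,d_c)(\lambda)=
\sum_eh_e(w;d_1,\dots,d_c)\max(\lambda-e,0), \]
with $\Hdg=0$ for $w<0$. This function is unchanged when the degrees
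are permuted or degrees equal to $1$ are added. The function
corresponding to $R_{i,k}$ is $L^{i-k}\Hdg(2k-i;d_1,\dots,d_{n-k})$.

Let $G$ be the zero set of a form and let $F\in D^{\geq0}$. Since
$\bP^n\setminus G$ is affine, $F|_G[-1]\in D^{\geq0}$ and
$H^a_c(\bP^n\setminus G,F)=0$ for $a<0$. So $H^a(F)\to H^a(G,F)$ is
bijective for $a<-1$ and injective for $a=-1$. By iteration, if $W$ is
the zero set of $n-w-1$ forms, then
\begin{equation}\label{ci}
E_W[w+1]\in D^{\geq0},\qquad H^w(W)=H^w(\bP^n).
\end{equation}

Call a set of $\bar{\bf F}_q$-points of an affine space \emph{large}
if it is nonempty and meets every line in an empty or cofinite set.
Dense open sets are large. The intersection of two large sets is
large, as one sees by joining a point of each by a line. A property
holds for a \emph{general} point if it holds on a large set.

For a divisor $B$, put $F_B=F|_B[-1]$. Let $z:B\to S$ be a general
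member of a base point free linear system on a variety $S$. For any
given complex $F$, the class of $B$ induces an isomorphism
\begin{equation}\label{purity}
F_B(-1)\cong z^!F[1].
\end{equation}
Indeed, this holds for the universal divisor, which is smooth over
$S$, and descends to a general member by generic base change
\cite{DE2} (see \cite[Lemma 3.2]{WZ2}). It follows that
$F\mapsto F_B$ commutes with perverse truncation, lowers the weight of
a pure perverse sheaf by one, and takes $\IC_S$ to $\IC_B$. Let $P$ be
perverse on $\bP^n$ and $B$ a general hypersurface of a given degree.
By \eqref{purity} and Artin's theorem, the restriction and Gysin maps
\begin{equation}\label{lef}
H^{-a-1}(P)\to H^{-a}(P_B),\qquad H^a(P_B)(-1)\to H^{a+1}(P)
\end{equation}
are bijective for $a>0$. For $a=0$ the first is injective and the
second is surjective. Surjectivity of the second map for $a\geq0$
requires only $P\in D^{\leq0}$.

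Let $\be=(e_1,\dots,e_s)$ be a list of positive integers. By
Proposition \ref{DK}, the function
\[ \mu(F;\be)=\|H^0(F_{B_1\cdots B_s})\|
=\|H^{-s}(B_1\cap\dots\cap B_s,F)\| \]
takes one and the same value for general hypersurfaces $B_a$ of
degrees $e_a$. It is symmetric in the $e_a$, and it equals
$\mu(F_{B_1};e_2,\dots,e_s)$ for general $B_1$. For $F\in D^{\geq0}$
and $s\geq1$, put
\[ \nu(F;\be)=\mu(F;\be)-\|H^{-s}(F)\|. \]
This is the function attached to the cokernel of the restriction map,
so $0\leq L\nu\leq\nu$. For perverse $P$, put
$\delta_d(P)=\mu(P;d)-\mu(P;1)$. By \eqref{lef},
\begin{equation}\label{basic}
\mu(P;1)\geq\|H^{-1}(P)\|,\qquad L\mu(P;1)\geq\|H^1(P)\|,\qquad
\nu(P;d)\geq\delta_d(P).
\end{equation}

\begin{lemma}\label{additive}
The function $\delta_d$ is additive in short exact sequences of
perverse sheaves.
\end{lemma}

\begin{proof}
The sum $\sum_a(-1)^a\|H^a(P_B)\|$ is additive. By \eqref{lef}, its
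terms with $a\neq0$ do not depend on the degree of $B$.
\end{proof}

The next lemma is the degeneration principle of Katz \cite{KA2} and
Wan--Zhang \cite{WZ3}.

\begin{lemma}\label{special}
If $F\in D^{\geq0}$ and $G$ is the zero set of any form $g$ of degree
$d$, then $\|H^{-1}(G,F)\|\leq\mu(F;d)$.
\end{lemma}

\begin{proof}
Let $b$ be a general form of degree $d$, and let $\cV$ be the sheaf on
$\bA^1$ with stalks $H^{-1}(\{g=tb\},F)$. The projection $\pi$ of
$\{g\neq tb\}\subseteq\bP^n\times\bA^1$ to $\bA^1$ is affine, so
$R\pi_!F[1]\in D^{\geq0}$. Hence $R^0\pi_!F$ has no nonzero section
with finite support. The sheaf $\cV$ contains the constant sheaf
$H^{-1}(F)$, and the quotient is a subsheaf of $R^0\pi_!F$. So the
stalk $\cV_0$ injects into the inertia invariants at $0$, and
Proposition \ref{boundary} applies.
\end{proof}

\section{Degeneration of a hypersurface}

Let $M$ be a pure perverse sheaf of weight $w+1$ on $\bP^n$. Let $g$
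be a form of degree $d$ with zero set $z:G\to\bP^n$, and suppose that
no simple constituent of $M$ is supported on $G$. Then $N=z^*M[-1]$ is
perverse of weights $\leq w$, and $z^!M[1]$ is perverse of weights
$\geq w+2$. Put $K=W_{w-1}N$ and $R=N/K$, so that $R$ is pure of
weight $w$.

\begin{proposition}\label{degen}
One has
\[ \mu(M;d)\geq\|H^0(N)\|+L\nu(K;d)-\|\im(H^1(K)\to H^1(N))\|. \]
\end{proposition}

We prepare for the proof. Let $b$ be a general form of degree $d$,
with zero set $B$. Let $\cB$ be the pullback of $M[-1]$ to
$\{g=tb\}\subseteq\bP^n\times\bA^1$, and let
$\iota:\bP^n\to\bP^n\times\bA^1$ be the fibre $t=0$. Then
$\iota^*\cB=N$. Put $C=\iota^!\cB[2]$. The class of the divisor $t=0$
and the map $\iota^!\to\iota^*$ give morphisms
\[ N(-1)\xrightarrow{\gamma}C\xrightarrow{\rho}N[2]. \]
The composite is zero on cohomology, because this divisor has trivial
normal bundle. The following lemma is a form of Verdier's result on
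the restriction of a specialization to the zero section \cite{VE}.

\begin{lemma}\label{axis}
The morphism $\gamma$ is an isomorphism at the points of $B$.
\end{lemma}

\begin{proof}
By generic base change, it suffices to prove this with $b$ the
universal form, on $\bP^n\times\bA^1\times\bA$, where $\bA$ is the
space of forms. Work over a standard affine chart $U\subseteq\bP^n$.
The map $(x,t,b)\mapsto(x,t,b(x))$ to $U\times\bA^2$ is smooth. Write
$(x,t,y)$ for the coordinates on its target. Then $\cB$ is the
pullback of the complex $\cB_0$ obtained by pulling $M[-1]$ back to
$\{g(x)=ty\}$, and we must prove the assertion for $\cB_0$ along
$y=0$.

Now $\cB_0$ is equivariant for the action
$(x,t,y)\mapsto(x,\lambda t,\lambda^{-1}y)$. By Proposition
\ref{braden}, applying $\iota^!$ commutes with restricting to $y=0$.
The restriction of $\cB_0$ to $y=0$ is the pullback of $N$ to
$U\times\bA^1$, and for such a pullback the class of $t=0$ induces an
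isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition \ref{degen}]
Complete $\gamma$ to a triangle $J\to N(-1)\to C$, and let $j$ be the
inclusion of $\bP^n\setminus B$. By Lemma \ref{axis}, $J=j_!j^*J$.
Away from $B$, the variety $\{g=tb\}$ is the graph of $g/b$, so
$j^*C=j^*z^!M[1]$. This is perverse of weights $\geq w+2$, while
$K(-1)$ has weights $\leq w+1$. Since $j_!$ is $t$-exact, it follows
that $J\in D^{\geq0}$ and $j_!j^*K(-1)\subseteq\cH^0(J)$. We obtain a
morphism of triangles
\begin{equation}\label{tri}
\begin{array}{ccccc}
j_!j^*K(-1)&\longrightarrow&K(-1)&\longrightarrow&K_B(-1)[1]\\
\downarrow&&\downarrow&&\downarrow\\
J&\longrightarrow&N(-1)&\longrightarrow&C.
\end{array}
\end{equation}
By Artin's theorem, $H^a(J)=0$ for $a<0$. The left vertical arrow is
injective on $H^0$ for the same reason, since its cone lies in
$j_!D^{\geq0}$. Thus $\gamma$ is surjective on $H^{-2}$ and injective
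on $H^{-1}$, and \eqref{tri} gives an injection
\[ V:=\bigl(H^0(K_B)/H^{-1}(K)\bigr)(-1)\hookrightarrow
\bar{V}:=H^{-1}(C)/H^{-1}(N)(-1). \]
Here $\|V\|=L\nu(K;d)$. The morphism $\rho$ induces a map
$\bar\rho:\bar{V}\to H^1(N)$.

By \eqref{purity}, the composite $K_B(-1)[1]\to C\to N[2]\to R[2]$ is
adjoint to a morphism $K_B\to R_B$. This is zero, because $K_B$ has
weights $\leq w-2$ and $R_B$ is pure of weight $w-1$. Hence
$\bar\rho(V)$ lies in the image of $H^1(K)$, and
\begin{equation}\label{kernel}
\|\ker\bar\rho\|\geq L\nu(K;d)-\|\im(H^1(K)\to H^1(N))\|.
\end{equation}

Let $\cG$ be the geometric generic stalk of the direct image of $\cB$
on $\bA^1$, and let $I$ be the inertia group at $0$. The sequence of
cohomology with supports in $t=0$ reads
\[ H^{-2}(C)\xrightarrow{\rho}H^0(N)\to H^0(I,\cG)\to
H^{-1}(C)\xrightarrow{\rho}H^1(N), \]
where the middle term is hypercohomology. The first map is zero, since
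$\gamma$ is surjective on $H^{-2}$. Therefore
\[ \|H^0(I,\cG)\|=\|H^0(N)\|+L\|H^{-1}(N)\|+\|\ker\bar\rho\|. \]
On the other hand, $H^0(I,\cG)$ is an extension of the invariants
$(H^0\cG)^I$ by $H^1(I,H^{-1}\cG)$. By the Lefschetz theorem,
$H^{-1}\cG=H^{-2}(M)=H^{-1}(N)$ with trivial action of $I$, so
$H^1(I,H^{-1}\cG)=H^{-1}(N)(-1)$. Hence
\[ \|(H^0\cG)^I\|=\|H^0(N)\|+\|\ker\bar\rho\|. \]
The left side is at most $\mu(M;d)$ by Proposition \ref{boundary}, and
\eqref{kernel} finishes the proof.
\end{proof}

We first apply this to a union of two general hypersurfaces.

\begin{corollary}\label{split}
Let $M$ be any pure perverse sheaf and let $1\leq e<d$. Then
\begin{equation}\label{split1}
\mu(M;d)\geq\mu(M;1)+\mu(M;e)+\nu(M;1,e)+L\nu(M;1,e,d)-L\|H^{-3}(M)\|,
\end{equation}
and consequently
\begin{equation}\label{split2}
\nu(M;d)\geq\nu(M;e)+L\nu(M;1,e)+L\nu(M;1,e,d).
\end{equation}
\end{corollary}

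\begin{proof}
Take $g=l^{d-e}b'$, where $l$ and $b'$ are general forms of degrees
$1$ and $e$, with zero sets $H$ and $B'$. The Mayer--Vietoris sequence
shows that $K=M_{HB'}$ and $R=M_H\oplus M_{B'}$. By \eqref{lef}, the
image of $H^{-1}(R)\to H^0(K)$ is $H^{-2}(M)$. So the cohomology
sequence of $0\to K\to N\to R\to0$ gives
\begin{multline*}
\|H^0(N)\|-\|\im(H^1(K)\to H^1(N))\|\\
=\mu(M;1)+\mu(M;e)+\nu(M;1,e)-\|H^1(K)\|.
\end{multline*}
We have $H^{-1}(K)=H^{-3}(M)$, and $H^1(K)\cong H^{-1}(K)(-1)$ by hard
Lefschetz. Thus \eqref{split1} follows from Proposition \ref{degen}.
For \eqref{split2}, subtract $\|H^{-1}(M)\|$ from both sides. Then use
$\nu\geq L\nu$ and $\mu(M;1)\geq\|H^{-1}(M)\|\geq L\|H^{-3}(M)\|$, the
last step again by hard Lefschetz.
\end{proof}

\begin{lemma}\label{twice}
If $d\geq2$, then $\delta_d(P)\geq\mu(P;1)$ for every perverse sheaf
$P$.
\end{lemma}

\begin{proof}
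We use induction on the dimension of the support, the case $P=0$ being
trivial. The left side is additive and the right side is subadditive,
so we may assume that $P$ is pure. Let $P'=P_{HH'}$ for two general
hyperplanes. By \eqref{split1} with $e=1$,
\[ \delta_d(P)\geq\mu(P;1)+L\nu(P';d)-L\|H^{-1}(P')\|. \]
By \eqref{basic} and induction,
$\nu(P';d)\geq\delta_d(P')\geq\mu(P';1)\geq\|H^{-1}(P')\|$.
\end{proof}

We now return to arbitrary $M$ and $g$ as at the start of this
section.

\begin{proposition}\label{key}
Let $d\geq2$ and let $K'\subseteq N$ be a perverse subsheaf of weights
$\leq w-1$. Then
\[ \|H^0(N)\|+\|\ker(H^1(K')\to H^1(N))\|\leq\mu(M;d). \]
\end{proposition}

\begin{proof}
We have $K'\subseteq K$. By \eqref{basic} and Lemmas \ref{additive}
and \ref{twice},
\[ L\nu(K;d)\geq L\delta_d(K')+L\delta_d(K/K')
\geq\|H^1(K')\|+\|H^1(K/K')\|. \]
Also
\[ \|\im(H^1(K)\to H^1(N))\|\leq
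\|\im(H^1(K')\to H^1(N))\|+\|H^1(K/K')\|. \]
Substitute both inequalities into Proposition \ref{degen}.
\end{proof}

\section{Residual varieties}

In this section $X$ is the zero set of any forms $f_1,\dots,f_r$ of
degrees $d_1\geq\dots\geq d_r\geq2$. We allow $r=0$, $X=\emptyset$,
and $X=\bP^n$. As in the intersection algorithm of St\"uckrad and
Vogel \cite{SV}, choose successively
\[ g_a=u_{aa}f_a+\dots+u_{ar}f_r\qquad(1\leq a\leq r), \]
where $u_{ab}$ is a general form of degree $d_a-d_b$. Let $Y_a$ be the
zero set of $g_1,\dots,g_a$, with $Y_0=\bP^n$. The forms
$g_1,\dots,g_{a-1},f_a,\dots,f_r$ define $X$, so $g_a$ is a general
member of a linear system without base points on $Y_{a-1}\setminus X$.
By induction and \eqref{purity}, $Y_a\setminus X$ is empty or of pure
dimension $n-a$, and its intersection complex is $E[n-a]$. Let $S_a$
be its closure, and put
\[ M_a=\IC_{S_a},\qquad Q_a=\tau_{\geq0}(E_X[n-a]). \]

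Let $F$ be $M_a$ or $Q_a$, let $\be=(e_1,\dots,e_s)$, and put
$w=n-a-s$. There is a natural map
$H^w(\bP^n)\to H^0(F_{B_1\cdots B_s})$. We write $\mu^0(F;\be)$ for
the function attached to its cokernel, for general $B_1,\dots,B_s$.
The map factors through $H^{-s}(F)$, so
\begin{equation}\label{numu}
\nu(F;\be)\leq\mu^0(F;\be)\qquad(s\geq1).
\end{equation}

\begin{lemma}\label{hyper}
Let $w\geq0$, and let $F$ be either $\tau_{\geq0}(E_T[w])$ for a
closed set $T$, or $\IC_T$ for $T$ of pure dimension $w$. If $F\neq0$,
then $H^b(\bP^n)\to H^{b-w}(F)$ is injective for $b\leq2w$.
\end{lemma}

\begin{proof}
If $F\neq0$, then $T$ contains an irreducible variety $T'$ of
dimension $w$, and the map $E_T[w]\to\IC_{T'}$ factors through $F$.
The $w$-th power of the hyperplane class is nonzero in $IH^{2w}(T')$,
so the lower powers are nonzero too.
\end{proof}

\begin{proposition}\label{step}
For $1\leq a\leq r$ and any list $\be$, possibly empty,
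\[ \mu^0(Q_a;\be)+\mu^0(M_a;\be)\leq\nu(M_{a-1};d_a,\be). \]
If $X$ has pure dimension $n-a$ and $\be$ is empty, the same holds
with $\IC_X$ in place of $Q_a$.
\end{proposition}

\begin{proof}
Put $w=n-a-s$. If $w<0$ the left side is zero, so assume $w\geq0$. Let
$X'\subseteq Y\subseteq W$ be the intersections of
$X\subseteq Y_a\subseteq Y_{a-1}$ with general $B_1,\dots,B_s$. Let
$M$, $M'$, $Q$ be obtained from $M_{a-1}$, $M_a$, $Q_a$ by applying
$F\mapsto F_{B_1\cdots B_s}$. Then $M$ and $M'$ are the intersection
complexes of the closures of $W\setminus X'$ and $Y\setminus X'$, and
$Q=\tau_{\geq0}(E_{X'}[w])$. The sheaf $M$ and the form $g=g_a$
satisfy the hypotheses of section 3, whose notation we use.

We first compare $E_Y[w]$ with $N$. The natural map $E_W[w+1]\to M$ is
an isomorphism off $X'$. Its cone $\Gamma$ is therefore supported on
$G$, and $\Gamma\in D^{\geq-1}$ by \eqref{ci}. Restricting to $G$
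gives a triangle $E_Y[w]\to N\to\Gamma[-1]$. Hence $\cH^0(E_Y[w])$ is
a subsheaf of $N$. Comparing this triangle with
$E_W[w]\to M[-1]\to\Gamma[-1]$, we get an exact sequence
\[ H^w(W)\to H^w(Y)\oplus H^{-1}(M)\to H^0(N). \]
By \eqref{ci}, it follows that
\begin{equation}\label{MV}
\|H^w(Y)\|+\|H^{-1}(M)\|-\|H^w(\bP^n)\|\leq\|H^0(N)\|.
\end{equation}

Next we compare $E_Y[w]$, which lies in $D^{\geq0}$, with
$Q\oplus M'$. Let $j$ be the inclusion of $Y\setminus X'$ in $Y$.
Since $j_!E[w]\in D^{\leq0}$, the map $E_Y[w]\to Q$ is an isomorphism
on $\cH^b$ for $b>0$ and is surjective on $\cH^0$. Its kernel $A$ on
$\cH^0$ is a quotient of $\cH^0(j_!E[w])$. So $A$ has weights
$\leq w$, and even over $\bar{\bf F}_q$ it has no nonzero quotient
supported on $X'$. The natural map $A\to M'$ is an isomorphism off
$X'$. It is therefore surjective, and its kernel $K'$ is supported on
$X'$. The sheaf $A/W_{w-1}A$ is geometrically semisimple, so it has no
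nonzero subsheaf supported on $X'$. Thus $K'$ has weights $\leq w-1$,
and we have a triangle
\begin{equation}\label{Ktri}
K'\to E_Y[w]\to Q\oplus M'.
\end{equation}

The inclusion $K'\to N$ factors through $E_Y[w]$. So \eqref{Ktri}
gives
\[ \|H^0(Q)\|+\|H^0(M')\|\leq\|H^w(Y)\|+\|\ker(H^1(K')\to H^1(N))\|. \]
By \eqref{MV} and Proposition \ref{key},
\[ \|H^0(Q)\|+\|H^0(M')\|-\|H^w(\bP^n)\|\leq\nu(M;d_a). \]
If $Q$ or $M'$ is nonzero, Lemma \ref{hyper} shows that the left side
is at least $\mu^0(Q_a;\be)+\mu^0(M_a;\be)$. If both are zero, there
is nothing to prove.

In the last case of the proposition, $Y$ has pure dimension $w$, the
complex $E_Y[w]$ is perverse, and it has no nonzero quotient with
support of smaller dimension. The same weight argument shows that the
surjection $E_Y[w]\to\IC_Y=\IC_X\oplus M'$ has a kernel of weights
$\leq w-1$. This replaces \eqref{Ktri}, and the rest of the proof is
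unchanged.
\end{proof}

\begin{corollary}\label{hodge}
For $0\leq a\leq r$ and $a+s\geq1$,
\[ \mu^0(Q_a;\be)+\mu^0(M_a;\be)\leq\Hdg(n-a-s;d_1,\dots,d_a,\be). \]
If $X$ has pure dimension $n-a$ and $\be$ is empty, the same holds
with $\IC_X$ in place of $Q_a$.
\end{corollary}

\begin{proof}
For $a=0$, one of $Q_0$, $M_0$ is $E_{\bP^n}[n]$ and the other is
zero. The assertion is then the theorem for smooth complete
intersections, \cite{MA} or \cite[Theorem 1.1]{AS}. For $a>0$,
Proposition \ref{step} and \eqref{numu} bound the left side by
$\mu^0(M_{a-1};d_a,\be)$, and we use induction on $a$.
\end{proof}

\section{The perverse filtration and the Newton polygon}

Keep the notation of section 4. For use in section 6, we work on the
zero set $G$ of one further form, which may be zero. Let $F_k$ be the
image of $H^i(G,\tau_{\leq k}E_X)$ in $H^i_\prim(X\cap G)$. By
\eqref{ci}, $F_k=0$ for $k<n-r$. Write $k=i-j=n-a$. The triangle
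$\tau_{\leq k-1}E_X\to E_X\to Q_a[-k]$ gives an injection
\begin{equation}\label{inj}
H^i_\prim(X\cap G)/F_{k-1}\hookrightarrow H^j(G,Q_a)/H^i(\bP^n).
\end{equation}
Here and below, a quotient by $H^i(\bP^n)$ means the quotient by its
image. The next lemma controls the filtration by general linear
sections, an idea for which we refer to de Cataldo and Migliorini
\cite{CM}.

\begin{lemma}\label{piece}
Let $j\geq0$, and let $Q=(Q_a)_{H_1\cdots H_j}$ for general
hyperplanes $H_1,\dots,H_j$. Then $F_k/F_{k-1}$ is a subquotient of
$A_j(-j)$, where
\[ A_j=\im\bigl(H^0(G,\cH^0(Q))\to H^0(G,Q)/H^{i-2j}(\bP^n)\bigr). \]
If $2j>i$, then $A_j=0$.
\end{lemma}

\begin{proof}
Under \eqref{inj}, $F_k/F_{k-1}$ lands in the image of
$H^j(G,\cH^0(Q_a))$. Since $\cH^0(Q_a)|_G\in D^{\leq0}$, the iterated
Gysin map $H^0(G,\cH^0(Q))(-j)\to H^j(G,\cH^0(Q_a))$ is surjective.
Gysin maps are functorial in the complex and preserve the powers of
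the hyperplane class. This proves the first assertion. The second
holds because $\cH^0(Q)$ is $\cH^{i-2j}$ of a constant sheaf, and a
constant sheaf lies in $D^{\geq0}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{graded} and \ref{IH}]
Take $G=\bP^n$. For $k<i$, let $P_{i,k}$ be the polynomial of
$F_k/F_{k-1}$, and let $P_{i,i}$ be that of $H^i_\prim(X)/F_{i-1}$.
These are trivial outside the range stated in Theorem \ref{graded}:
use Lemma \ref{piece} for $k<i/2$, and the vanishing of $Q_{n-k}$ for
$k>m$. Write $1^j$ for a list of $j$ ones. By Lemma \ref{piece} for
$k<i$, and by \eqref{inj} for $k=i$, the function attached to
$P_{i,k}$ is at most $L^j\mu^0(Q_{n-k};1^j)$. By Corollary
\ref{hodge}, this is at most $L^{i-k}\Hdg(2k-i;d_1,\dots,d_{n-k})$,
which proves Theorem \ref{graded}. Theorem \ref{IH} is the last
assertion of Corollary \ref{hodge}.
\end{proof}

We can now reduce Theorem \ref{main} to the case $i\leq m$. Suppose
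that $i=m+j$ with $j>0$, and let $\Lambda$ be a general linear
subspace of codimension $j$. Since $E_X[m]\in D^{\leq0}$, the Gysin
map
\[ H^{m-j}_\prim(X\cap\Lambda)(-j)\to H^i_\prim(X) \]
is surjective. The variety $X\cap\Lambda\subseteq\Lambda$ has
dimension $m-j$ and codimension $c$, and it inherits condition (a) or
(b) from $X$. So it suffices to prove the theorem for $X\cap\Lambda$
in degree $m-j$. From now on, $i\leq m$ and $c=n-i$.

\begin{proof}[Proof of Theorem \ref{main} in case {\rm(b)}]
Away from a finite set, $E_X[i]\in D^{\geq0}$. So for $k<i$ the sheaf
$\cH^k(E_X)$ has finite support, and $H^{i-k}(\cH^k(E_X))=0$. Hence
$F_{i-1}=0$ and $P_i=P_{i,i}$, and Theorem \ref{graded} applies.
\end{proof}

\section{Equations of unequal degrees}

In case (a) all the pieces of the filtration can be nonzero, and we
must bound their sum by a single Hodge polygon. Put $d=d_1$, let $G$
be the zero set of $f_1$, and let $Z$ be the zero set of
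$f_2,\dots,f_r$, so that $X=Z\cap G$. We apply sections 4 and 5 with
$Z$ in place of $X$. Thus $M_a$ and $Q_a$ are now attached to $Z$ and
are defined for $0\leq a\leq r-1$, and the $a$-th equation has degree
$d_{a+1}$. The filtration $F_k$ is a filtration of $H^i_\prim(X)$.

Consider first \eqref{inj} with $k=i+1$ and $a=c-1$. The space
$H^{-1}(Q_{c-1})$ injects into the cohomology of every hypersurface
section, so the image of $H^i(\bP^n)$ is the same for $G$ as for a
general hypersurface. Lemma \ref{special} therefore gives
\begin{equation}\label{top}
\|H^i_\prim(X)/F_i\|\leq\mu^0(Q_{c-1};d).
\end{equation}
The other pieces are estimated as follows.

\begin{lemma}\label{three}
Let $j\geq0$ and $a=c+j\leq r-1$. The space $A_j$ of Lemma \ref{piece}
satisfies
\[ \|A_j\|\leq\mu^0(Q_a;1^j)+L\mu^0(Q_a;1^{j+1})
+L\mu^0(Q_a;1^{j+1},d). \]
\end{lemma}

\begin{proof}
Let $Q$ be as in Lemma \ref{piece}, and put $P=\cH^0(Q)$, $w=i-2j$,
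and $U=\bP^n\setminus G$. We may assume that $w\geq0$ and $Q\neq0$.
The exact sequence
\[ H^0(Q)\to H^0(G,Q)\xrightarrow{\partial}H^1_c(U,Q)\to H^1(Q) \]
gives $\|A_j\|\leq\mu^0(Q_a;1^j)+\|\partial A_j\|$.

Let $H$ be a general hyperplane. The extension by zero of $P|_U$ is
perverse, so the Gysin map $H^0_c(U,P_H)(-1)\to H^1_c(U,P)$ is
surjective. Hence $\partial A_j$ lies in the Gysin image of $V(-1)$,
where $V$ is the kernel of the composite
\[ H^0_c(U,Q_H)\to H^0(Q_H)\to H^1(Q)(1), \]
the second arrow being the Gysin map. By Lemma \ref{hyper}, the second
arrow is injective on the image of $H^{w-1}(\bP^n)$. So the image of
$V$ in $H^0(Q_H)$ contributes at most $\mu^0(Q_a;1^{j+1})$ to $\|V\|$.
The kernel of the first arrow is $H^{-1}(G,Q_H)/H^{-1}(Q_H)$. By Lemma
\ref{special} and \eqref{numu}, it contributes at most
$\nu(Q_H;d)\leq\mu^0(Q_a;1^{j+1},d)$. Since
$\|\partial A_j\|\leq L\|V\|$, the lemma follows.
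\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in case {\rm(a)}]
For $0\leq j\leq r-c$, put
\[ u_j=L^j\nu(M_{c+j-1};1^j,d)\geq0. \]
We claim that for $0\leq j<r-c$,
\begin{equation}\label{tele}
\|F_{i-j}/F_{i-j-1}\|+u_{j+1}\leq u_j.
\end{equation}
Put $a=c+j$ and $e=d_{a+1}$. Then $e\leq d_{c+1}<d$ by hypothesis (a).
Let $M=(M_{a-1})_{H_1\cdots H_j}$ for general hyperplanes, so that $M$
is pure and $u_j=L^j\nu(M;d)$. Three applications of Proposition
\ref{step}, with \eqref{numu} in the last, give
\begin{align*}
\mu^0(Q_a;1^j)&\leq\nu(M;e),\\
\mu^0(Q_a;1^{j+1})&\leq\nu(M;1,e),\\
\mu^0(Q_a;1^{j+1},d)+\nu(M_a;1^{j+1},d)&\leq\nu(M;1,e,d).
\end{align*}
By Lemma \ref{three} and \eqref{split2},
\[ \|A_j\|+L\nu(M_a;1^{j+1},d)
\leq\nu(M;e)+L\nu(M;1,e)+L\nu(M;1,e,d)\leq\nu(M;d). \]
Applying $L^j$ and using Lemma \ref{piece}, we get \eqref{tele}.

Since $Z$ is defined by $r-1$ forms, $F_{n-r}=0$. Summing \eqref{tele}
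over $j$ therefore gives
\[ \|F_i\|\leq u_0\leq\mu^0(M_{c-1};d). \]
Together with \eqref{top} and Corollary \ref{hodge}, this yields
\[ \|H^i_\prim(X)\|\leq\mu^0(Q_{c-1};d)+\mu^0(M_{c-1};d)
\leq\Hdg(i;d_2,\dots,d_c,d_1), \]
which is the assertion.
\end{proof}

Finally, suppose that neither (a) nor (b) holds. Then $r>c$ and
$d_1=\dots=d_{c+1}=d$. Adjoin the equation $x_0f_1=0$, of degree
$d+1$. This does not change $X$, and the new system satisfies (a). Its
$c$ largest degrees are $d+1,d,\dots,d$. This completes the proof of
Theorem \ref{main}.

\section{Appendix}

We record here three general results used above. Let $\cV$ be a mixed
lisse sheaf on a dense open subset $U$ of an affine space $\bA$ over a
finite field. The first result is \cite[Theorem 1.3.3(i),(ii)]{DK}. It
applies because the Frobenius eigenvalues of a mixed sheaf are
algebraic.

\begin{proposition}\label{DK}
There is a polygon $\Pi$ such that the Newton polygon of $\cV$ at
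every closed point of $U$ lies on or above $\Pi$. The set of closed
points where equality holds is nonempty and meets every curve in $U$
in an open set. In particular, it is large.
\end{proposition}

The proof of the next result is the argument of Deligne's integrality
theorem \cite{DE1}, applied to exterior powers.

\begin{proposition}\label{boundary}
Let $\varphi:\bA^1\to\bA$ be a morphism whose image meets $U$, and let
$V$ be the space of inertia invariants of $\varphi^*\cV$ at $0$. Then
$\|V\|\leq\|\cV_x\|$ for general $x\in U$.
\end{proposition}

\begin{proof}
Put $T=\varphi^{-1}(U)\setminus\{0\}$, and enlarge the field so that
the points of $\bP^1\setminus T$ are rational. Fix $k\leq\dim V$. We
must show that all slopes of $\bigwedge^kV$ are at least $\Pi(k)$. Let
$\mathcal{W}$ be the twist of $\bigwedge^k\varphi^*\cV$ by a constant
sheaf of rank one and slope $-\Pi(k)$. By Proposition \ref{DK}, its
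slopes at all closed points of $T$ are nonnegative. Hence the
$L$-function of $\mathcal{W}$ on $T$ has $p$-adically integral
coefficients. The spaces $H^0(T,\mathcal{W})$ and
$H^2_c(T,\mathcal{W})(1)$ are subquotients of a stalk, so their slopes
are nonnegative. Since $H^0_c(T,\mathcal{W})=0$, the trace formula
shows that the slopes of $H^1_c(T,\mathcal{W})$ are nonnegative. The
exact sequence
\[ H^0(T,\mathcal{W})\to\bigoplus_{x\in\bP^1\setminus T}
\mathcal{W}^{I_x}\to H^1_c(T,\mathcal{W}) \]
gives the same for the inertia invariants $\mathcal{W}^{I_0}$, which
contain the twist of $\bigwedge^kV$.
\end{proof}

The last result is a special case of Braden's theorem on hyperbolic
localization \cite[Theorem 1]{BR}.

\begin{proposition}\label{braden}
Let $S$ be a smooth variety, and let ${\bf G}_m$ act on $S\times\bA^2$
by $(x,t,y)\mapsto(x,\lambda t,\lambda^{-1}y)$. Let $\iota$ and
$\kappa$ be the inclusions of $\{t=0\}$ and $\{y=0\}$. Let $\kappa_0$
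and $\iota_0$ be the inclusions of $\{t=y=0\}$ into $\{t=0\}$ and
$\{y=0\}$, respectively. For every equivariant complex $F$, the base
change map $\kappa_0^*\iota^!F\to\iota_0^!\kappa^*F$ is an
isomorphism.
\end{proposition}

\begin{thebibliography}{99}

\bibitem{AS} A. Adolphson and S. Sperber, \emph{On the zeta function
of a projective complete intersection}, Illinois J. Math. {\bf 52}
(2008).

\bibitem{BBD} A. Beilinson, J. Bernstein, and P. Deligne,
\emph{Faisceaux pervers}, Ast\'erisque {\bf 100} (1982).

\bibitem{BR} T. Braden, \emph{Hyperbolic localization of intersection
cohomology}, Transform. Groups {\bf 8} (2003); arXiv:math/0202251.

\bibitem{CM} M. A. de Cataldo and L. Migliorini, \emph{The perverse
filtration and the Lefschetz hyperplane theorem}, Ann. of Math.
{\bf 171} (2010).

\bibitem{DE1} P. Deligne, \emph{Th\'eor\`eme d'int\'egralit\'e},
appendix to Expos\'e XXI of SGA 7 II, Lecture Notes in Math. {\bf 340},
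Springer, 1973.

\bibitem{DE2} P. Deligne, \emph{Th\'eor\`emes de finitude en
cohomologie $\ell$-adique}, SGA $4\frac12$, Lecture Notes in Math.
{\bf 569}, Springer, 1977.

\bibitem{DK} V. Drinfeld and K. Kedlaya, \emph{Slopes of
indecomposable $F$-isocrystals}, Pure Appl. Math. Q. {\bf 13} (2017);
arXiv:1604.00660.

\bibitem{DW} B. Dwork, \emph{On the zeta function of a hypersurface,
II}, Ann. of Math. {\bf 80} (1964).

\bibitem{EK} H. Esnault and N. Katz, \emph{Cohomological divisibility
and point count divisibility}, Compos. Math. {\bf 141} (2005).

\bibitem{EW} H. Esnault and D. Wan, \emph{Divisibility of Frobenius
eigenvalues on $\ell$-adic cohomology}, arXiv:2201.06013.

\bibitem{IL} L. Illusie, \emph{Ordinarit\'e des intersections
compl\`etes g\'en\'erales}, The Grothendieck Festschrift, Vol. II,
Birkh\"auser, 1990.

\bibitem{KA1} N. Katz, \emph{On a theorem of Ax}, Amer. J. Math.
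{\bf 93} (1971).

\bibitem{KA2} N. Katz, \emph{A semicontinuity result for monodromy
under degeneration}, Forum Math. {\bf 15} (2003).

\bibitem{MPT} L. Maxim, L. P\u{a}unescu, and M. Tib\u{a}r,
\emph{Vanishing cohomology and Betti bounds for complex projective
hypersurfaces}, arXiv:2004.07686.

\bibitem{MA} B. Mazur, \emph{Frobenius and the Hodge filtration
(estimates)}, Ann. of Math. {\bf 98} (1973).

\bibitem{PZZ} X. Pan, D. Zhang, and X. Zhang, \emph{Asymptotic Betti
bounds for hypersurfaces in a singular variety}, arXiv:2601.20179.

\bibitem{SV} J. St\"uckrad and W. Vogel, \emph{An algebraic approach
to the intersection theory}, Queen's Papers in Pure and Appl. Math.
{\bf 61} (1982).

\bibitem{VE} J.-L. Verdier, \emph{Sp\'ecialisation de faisceaux et
monodromie mod\'er\'ee}, Ast\'erisque {\bf 101--102} (1983).

\bibitem{WZ1} D. Wan and D. Zhang, \emph{Revisiting Dwork cohomology:
visibility and divisibility of Frobenius eigenvalues in rigid
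cohomology}, arXiv:2207.12633.

\bibitem{WZ2} D. Wan and D. Zhang, \emph{Hodge and Frobenius colevels
of algebraic varieties}, arXiv:2309.16290.

\bibitem{WZ3} D. Wan and D. Zhang, \emph{Betti number bounds for
varieties and exponential sums}, arXiv:2501.12623.

\end{thebibliography}

\end{document}
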